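\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\bL}{\mathbf L}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\title[$K$-theory of $q$-Gaussian algebras]{$K$-theory and absence of projections for $q$-Gaussian $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the $K$-theory of the $q$-Gaussian $C^*$-algebras for all $-1<q<1$, with finitely or countably many generators. The unital inclusion of $\C$ is a $KK$-equivalence, equivariantly for the Bogoliubov action of any second countable locally compact group. The proof has two parts. We deform the Fock representation along two explicit paths of $*$-homomorphisms, and we turn these paths into homotopies of Kasparov cycles on a $\Z/2$-graded Fock space. The theorem extends to mixed $q$-Gaussian algebras, $q$-Araki--Woods algebras and Yang--Baxter deformations. It follows that $q$-Gaussian $C^*$-algebras have no nontrivial projections, so every self-adjoint polynomial in $q$-Gaussians has an interval as its spectrum. We also obtain exact eigenvalue counts for all strongly convergent matrix models, and we compute the Cuntz semigroup and the invertible part of the extension semigroup.
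\end{abstract}

\maketitle

\section{Introduction}

The $q$-Gaussian variables of Bo\.zejko and Speicher \cite{BS91,BKS} are the operators $s_a=\ell_a+\ell_a^*$ in the Fock representation of the relations
\[
 \ell_a^*\ell_b=\delta_{ab}1+q\,\ell_b\ell_a^*,\qquad -1<q<1.
\]
For $q=0$ they form a free semicircular family. We write $A_q(H_\R)$ for the unital $C^*$-algebra they generate when $a$ runs through an orthonormal basis of a real Hilbert space $H_\R$. In this paper we determine the $K$-theory of $A_q(H_\R)$ for every $q$. In particular, we prove the analogue of the Kadison--Kaplansky conjecture for these algebras.

\vspace{0.3cm}

We first recall the history of the question. Kadison conjectured that the reduced $C^*$-algebra of a free group has no projections besides $0$ and $1$. Pimsner and Voiculescu proved this by computing its $K$-groups \cite{PV}. Cuntz \cite{Cuntz} and Julg and Valette \cite{JV} recast such computations as homotopies in $KK$-theory, and Germain's theorem on reduced free products \cite{Germain} covers $A_0(H_\R)$. The question also belongs to random matrix theory, since a spectral projection is the same thing as a gap in a limiting spectrum. Haagerup, Schultz and Thorbj{\o}rnsen \cite{HST} used GUE matrices to reprove the absence of projections in the free case, and they counted the eigenvalues between gaps exactly.

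For $q\ne0$ much of the structure of $A_q(\R^r)$, $r\geq2$, is now known. It is exact \cite{KN}. It is simple with a unique trace \cite{AJW}, and it is selfless, hence has stable rank one and strict comparison \cite{KP}. Caspers and Chen \cite{CC} constructed strongly convergent random matrix models for $|q|<\sqrt2-1$. They deduced that in this range the algebra is MF and its extension semigroup is not a group. Davis \cite[Theorem~13.1]{Davis} has since given strongly convergent models for all $q$.

These results leave the $K$-groups open. To the best of our knowledge, for $r\geq2$ the $K$-groups and the absence of projections were known only for $|q|<q_0(r)$. There the free monotone transport of Guionnet and Shlyakhtenko \cite{GS} gives $A_q(\R^r)\cong A_0(\R^r)$, with a constant $q_0(r)$ that tends to zero as $r\to\infty$. No such isomorphism exists for infinitely many generators and $q\neq0$ \cite{BCKW}. Kuzmin \cite{Kuzmin} identified the larger algebra $C^*(\ell_1,\dots,\ell_r)$ with the Cuntz--Toeplitz algebra. This shows that $\Z[1]$ is a direct summand of $K_0(A_q(\R^r))$, but it gives no control of the complement.

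\subsection{The $KK$-equivalence for all $-1<q<1$}
An orthogonal representation $u$ of a group $G$ on $H_\R$ induces the Bogoliubov action $s(\xi)\mapsto s(u_g\xi)$ on $A_q(H_\R)$. Our main result is the following.

\begin{theorem}\label{thm:intro}
Let $-1<q<1$ and let $H_\R$ be a separable real Hilbert space. Then the unital inclusion $\C\to A_q(H_\R)$ is a $KK$-equivalence. In particular,
\[
 K_0(A_q(H_\R))=\Z[1]\cong\Z,\qquad K_1(A_q(H_\R))=0 .
\]
The inclusion is a $KK^G$-equivalence for every strongly continuous orthogonal representation of a second countable locally compact group $G$ on $H_\R$.
\end{theorem}

The range of $q$ is optimal: one generator gives the algebra $\C^2$ at $q=-1$, and the generators are unbounded at $q=1$. Theorem~\ref{thm:main} is a more general statement. It includes mixed $q$-Gaussian algebras, $q$-Araki--Woods algebras, and the finitely generated tracial Yang--Baxter deformations of \cite{BS94}.

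We outline the proof for $A=A_q(H_\R)$. The task is to show that the identity of $A$ factors through $\C$ in $KK$-theory. In the first part we construct $*$-homomorphisms $A\to B(\F)\ot A$, where $\F$ is a Fock space, of the form
\begin{equation}\label{eq:intro}
 s_a\longmapsto(\lambda_a+\lambda_a^*)\ot1+c\,q^N\ot s_a,\qquad 0\le c\le1 .
\end{equation}
Here $N$ is the number operator, and the creation operators $\lambda_a$ satisfy
\[
 \lambda_a^*\lambda_b=\delta_{ab}(1-c^2q^{2N})+q\,\lambda_b\lambda_a^* .
\]
At $c=0$ the map is \emph{scalar}, meaning that its range lies in $B(\F)\ot1$. At $c=1$ the vacuum splits off a copy of $\mathrm{id}_A$. If $q=0$, the complementary summand is scalar, as in the homotopy of Julg and Valette. If $q\neq0$ it is not scalar. We show that it is the endpoint of a second path of the same kind, which again starts at a scalar map. Both paths exist for all $|q|<1$ because the relevant Gram operators factor explicitly.

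In the second part we need a Fredholm operator that almost commutes with both paths. We double the one-particle space, declare the new copy odd, and take the phase of a Dirac operator on the resulting Fock space. This phase commutes exactly with all Gram operators. Its commutators can therefore be computed at $q=0$. The construction does not require $q^N$ to be compact, which is why infinite-dimensional representations of arbitrary groups are allowed.

Several of the ideas have well-known ancestors. Formula \eqref{eq:intro} is modelled on the coproduct of a quantum group applied to a Verma module; compare \cite{Rosso} and the chord algebra of Lin and Stanford \cite{LS}. The factorization is of the type found by Zagier \cite{Zagier} and Bo\.zejko \cite{Boz}. An almost invariant operator with compact resolvent is used in a similar way by Higson and Kasparov \cite{HK}.

\subsection{Projections, spectral gaps and matrix models}
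Theorem~\ref{thm:intro} implies that $A_q(H_\R)$ has no nontrivial projections. More generally, the spectrum of a self-adjoint polynomial in $q$-Gaussians with $D\times D$ matrix coefficients has at most $D$ components. The mass of each component is a multiple of $1/D$ (Theorem~\ref{thm:gaps}).

This has a consequence for every strongly convergent matrix model. With probability tending to one, the number of eigenvalues below a gap is \emph{exactly} the predicted integer multiple of the size of the model (Theorem~\ref{thm:count}). The coefficient dimension may grow as fast as the strong convergence permits. For the models of \cite{CC} it may exceed the size of the matrices.

\subsection{Further invariants}
For $2\le r<\infty$ we find that $A_q(\R^r)$ has the Elliott invariant and the Cuntz semigroup of the Jiang--Su algebra. These invariants therefore detect neither $q$ nor $r$. The only invertible element of $\mathrm{Ext}(A_q(\R^r))$ is zero, which complements the result of Caspers and Chen. Finally, $A_q(H_\R)\rtimes_rG$ has the same $K$-theory as $C^*_r(G)$, whether or not $G$ is known to satisfy the Baum--Connes conjecture.

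\subsection{Paper overview}
Section~\ref{sec:prelim} contains the definitions. The two paths are constructed in Section~\ref{sec:paths} and the Fredholm operator in Section~\ref{sec:fredholm}. Section~\ref{sec:main} proves the main theorem, and Section~\ref{sec:apps} gives the applications.

\section{Preliminaries}\label{sec:prelim}

Hilbert spaces are separable, and tensor products of $C^*$-algebras are minimal. The group $G$ is second countable and locally compact.

\subsection{Twists}
A \emph{twist} on a complex Hilbert space $H$ is a self-adjoint operator $T$ on $H\ot H$ such that
\[
 \rho:=\|T\|<1,\qquad T_1T_2T_1=T_2T_1T_2 .
\]
Here $T_k$ acts on the tensor factors $k$ and $k+1$. Let $\B_m\subset B(H^{\ot m})$ be the unital $C^*$-algebra generated by $T_1,\dots,T_{m-1}$. Put
\[
 C_0=1,\qquad C_m=T_mT_{m-1}\cdots T_1\in\B_{m+1}.
\]
The braid relation gives $T_kC_m=C_mT_{k+1}$ for $k<m$. Hence
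\begin{equation}\label{eq:slide}
 (x\ot1)C_m=C_m(1\ot x),\qquad x\in\B_m .
\end{equation}
In particular, $C_m^*C_m$ commutes with $1\ot\B_m$.

\subsection{The Fock representation}
Let $\F=\bigoplus_{m\ge0}H^{\ot m}$ carry its undeformed inner product, with $H^{\ot0}=\C\Omega$. The free creation operator is $\ell_0(\xi)v=\xi\ot v$. Define
\[
 R_{m+1}=\sum_{k=0}^{m}T_1\cdots T_k,\qquad P_0=1,\qquad P_{m+1}=(1\ot P_m)R_{m+1}.
\]
The operators $P_m$ are positive and invertible \cite{BS94,Boz}. They define the inner product of the twisted Fock space. We identify that space with $\F$ by means of $\bigoplus_mP_m^{1/2}$. The twisted creation operators then become $\ell(\xi)=L(\xi\ot\cdot\,)$, where
\[
 L:H\ot\F\to\F,\qquad L=P_{m+1}^{1/2}(1\ot P_m^{-1/2})\quad\text{on }H\ot H^{\ot m}.
\]
Since $R_{m+1}=1+T_1(1\ot R_m)$, this row operator satisfies the \emph{Wick relation}
\begin{equation}\label{eq:wick}
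 L^*L=1+(1\ot L)T_1(1\ot L^*).
\end{equation}
We write $\mathcal T(H,T)$ for the unital $C^*$-algebra generated by the $\ell(\xi)$.

The next lemma is a form of the Wold decomposition; compare \cite{JSW}. It will show that our deformations are continuous for the Fock space norm.

\begin{lemma}\label{lem:wold}
Let $\mathcal H=\bigoplus_{m\geq0}\mathcal H_m$ be a nonzero Hilbert space. Suppose that bounded operators $\bL:H\ot\mathcal H_m\to\mathcal H_{m+1}$ satisfy \eqref{eq:wick}. Then $\|\bL\|^2\le(1-\rho)^{-1}$, and the operators $\bL(\xi\ot\cdot\,)$ are jointly unitarily equivalent to a multiple of the $\ell(\xi)$.
\end{lemma}

\begin{proof}
The norms $\nu_m$ of $\bL$ on $H\ot\mathcal H_m$ satisfy $\nu_0\le1$ and $\nu_m^2\le1+\rho\nu_{m-1}^2$. This gives the bound.

The space $\mathcal W=\ker\bL^*$ is graded. Let $\bL_0$ be its inclusion in $\mathcal H$, and define $\bL_{m+1}=\bL(1\ot\bL_m)$ on $H^{\ot(m+1)}\ot\mathcal W$. By \eqref{eq:wick} and induction,
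\[
 \bL^*\bL_{m+1}=(1\ot\bL_m)(R_{m+1}\ot1).
\]
It follows that $\bL_k^*\bL_m=\delta_{km}P_m\ot1$. The operators $\bL_m(P_m^{-1/2}\ot1)$ therefore combine to an isometry $\F\ot\mathcal W\to\mathcal H$, which intertwines $L\ot1$ with $\bL$. It is onto by induction on the degree, because $\mathcal H_0\subset\mathcal W$ and $\mathcal H_{m+1}=\mathcal W_{m+1}\oplus\overline{\bL(H\ot\mathcal H_m)}$.
\end{proof}

\subsection{Gaussian algebras}

\begin{definition}\label{def:triple}
A \emph{Gaussian triple} $(H,T,H_\R)$ consists of a twist $T$ on $H$ and a closed real subspace $H_\R\subset H$, of one of the following two kinds.
\begin{enumerate}[(a)]
\item There is an orthogonal decomposition $H=\bigoplus_iH_i$ such that $H_\R=\bigoplus_i(H_\R\cap H_i)$ and
\[
 T(\xi\ot\eta)=q_{ij}\,\eta\ot\xi,\qquad\xi\in H_i,\ \eta\in H_j .
\]
Here $q_{ij}=q_{ji}\in\R$ and $\sup_{i,j}|q_{ij}|<1$.
\item The space $H$ is finite dimensional. For a real basis $(\eta_\alpha)$ of $H_\R$ there are self-adjoint operators $t_{\alpha\beta}$ on $H$ with
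\[
 T(\eta_\alpha\ot v)=\sum_\beta t_{\alpha\beta}v\ot\eta_\beta,\qquad v\in H .
\]
\end{enumerate}
The \emph{Gaussian algebra} of the triple is the unital $C^*$-algebra generated by $s(\xi)=\ell(\xi)+\ell(\xi)^*$, $\xi\in H_\R$.

An \emph{action} of $G$ on the triple is a strongly continuous unitary representation $u$ on $H$ such that $u_g$ preserves $H_\R$ and $u_g\ot u_g$ commutes with $T$. In case (a) we also require $u_gH_i=H_i$. Then $G$ acts continuously on the Gaussian algebra by $s(\xi)\mapsto s(u_g\xi)$.
\end{definition}

The algebra $A_q(H_\R)$ is case (a) with one summand and $H$ the complexification of $H_\R$. Its vacuum state $\tau$ is a faithful trace \cite{BKS}. Several summands give the mixed $q$-Gaussian algebras. Other real subspaces give the $q$-Araki--Woods algebras of \cite{Hiai}. If $(\eta_\alpha)$ is an orthonormal basis of $H$, then (b) is the cyclicity condition of \cite{BS94} for the vacuum state to be a trace.

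\subsection{Kasparov cycles}\label{subsec:kk}
We refer to \cite{Kas,Bla} for $KK$-theory. For separable unital $G$-$C^*$-algebras $A$ and $B$, we only need cycles given by the following data:
\begin{itemize}
\item a $\Z/2$-graded Hilbert space $\V$ with an even unitary representation $U$ of $G$;
\item an equivariant unital $*$-homomorphism $\pi:A\to B(\V)\ot B$ with even range;
\item an odd self-adjoint $F\in B(\V)$ such that $1-F^2$ and $U_gFU_g^*-F$ are compact, $g\mapsto U_gFU_g^*$ is norm continuous, and $[F\ot1,\pi(A)]\subset K(\V)\ot B$.
\end{itemize}
They define a class $[\V,\pi,F]\in KK^G(A,B)$ on the Hilbert module $\V\ot B$. The commutator condition only has to be checked on self-adjoint generators of $A$.

\section{Two deformations of the Fock representation}\label{sec:paths}

In this section $T$ is an arbitrary twist. For $d\in\{0,1\}$ put $\F^d=\bigoplus_{m\ge d}H^{\ot m}$. Thus $\F^0=\F=\C\Omega\oplus\F^1$.

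\subsection{Deformed inner products}
For $c\in[0,1]$ and $m\geq d$, define $R^d_m(c),P^d_m(c)\in\B_m$ by $R^d_d(c)=0$, $P^d_d(c)=1$ and
\begin{equation}\label{eq:recursion}
\begin{aligned}
 R^d_{m+1}(c)&=1-c^2C_m^*C_m+T_1(1\ot R^d_m(c)),\\
 P^d_{m+1}(c)&=(1\ot P^d_m(c))\,R^d_{m+1}(c).
\end{aligned}
\end{equation}
The term $T_1(1\ot R^d_m(c))$ is read as zero when $m=d$. These operators are polynomials in $c$, and $P^d_m(0)=P_{m-d}\ot1_{H^{\ot d}}$.

\begin{lemma}[Positivity]\label{lem:positive}
If $(d,c)\ne(0,1)$, then every $P^d_m(c)$ is positive and invertible. Moreover,
\begin{equation}\label{eq:limit}
 \lim_{c\to1}\frac{P^0_m(c)}{1-c^2}=P^1_m(1),\qquad m\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $d$ and drop it from the notation. For $m\geq d$ put
\[
 \Theta_{m+1}=\begin{cases}C_m,&d=0,\\T_mC_m,&d=1.\end{cases}
\]
Define $Z_m\in\B_m$ by $Z_d=1$ and $Z_{m+1}=(1-c^2\Theta_{m+1})(1\ot Z_m)$. We claim that
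\begin{equation}\label{eq:intertwine}
 R_{m+1}(0)\,Z_{m+1}=(1\ot Z_m)\,R_{m+1}(c),\qquad m\geq d.
\end{equation}

For $m=d$ both sides equal $1-c^2C_d^*C_d$. Let $m>d$. From the definitions,
\begin{gather*}
 R_{m+1}(0)=R_m(0)\ot1+T_1\cdots T_{m-d},\\
 T_1\cdots T_{m-d}\,\Theta_{m+1}=C_m^*C_m,\qquad \Theta_{m+1}=(1\ot\Theta_m)T_1 .
\end{gather*}
By \eqref{eq:slide} we also have $(R_m(0)\ot1)\Theta_{m+1}=\Theta_{m+1}(1\ot R_m(0))$. For $d=1$ this uses that $R_m(0)$ involves only $T_1,\dots,T_{m-2}$ and so commutes with $T_m$. Therefore
\[
 R_{m+1}(0)\Theta_{m+1}=C_m^*C_m+(1\ot\Theta_m)T_1(1\ot R_m(0)).
\]
Subtracting $c^2$ times this from $R_{m+1}(0)=1+T_1(1\ot R_m(0))$ gives
\begin{multline*}
 R_{m+1}(0)(1-c^2\Theta_{m+1})\\
 =1-c^2C_m^*C_m+\bigl(1\ot(1-c^2\Theta_m)\bigr)T_1(1\ot R_m(0)).
\end{multline*}
Multiply on the right by $1\ot Z_m$, which commutes with $C_m^*C_m$. By induction $R_m(0)Z_m=(1\ot Z_{m-1})R_m(c)$, and $T_1$ commutes with $1\ot1\ot Z_{m-1}$. The right side thus becomes
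\[
 (1\ot Z_m)\bigl(1-c^2C_m^*C_m+T_1(1\ot R_m(c))\bigr).
\]
This proves \eqref{eq:intertwine}.

By \eqref{eq:recursion}, \eqref{eq:intertwine} and induction, we obtain the factorization
\[
 P_m(c)=P_m(0)\,Z_m .
\]
We have $\|\Theta_{m+1}\|\le\rho$ for $m\ge1$, while $\Theta_1=1$ occurs only for $d=0$. Hence $P_m(c)$ is invertible unless $(d,c)=(0,1)$.

For $m>d$ we may now substitute $R_m(c)=(1\ot P_{m-1}(c))^{-1}P_m(c)$ in \eqref{eq:recursion}:
\begin{equation}\label{eq:symmetric}
\begin{aligned}
 P_{m+1}(c)={}&(1\ot P_m(c))(1-c^2C_m^*C_m)\\
 &+(1\ot P_m(c))\,T_1\,(1\ot1\ot P_{m-1}(c)^{-1})\,(1\ot P_m(c)).
\end{aligned}
\end{equation}
For $m=d$ the same formula holds without the second line. The two factors in the first line commute, and so do the two middle factors in the second. By induction every $P_m(c)$ is self-adjoint. A norm continuous path of invertible self-adjoint operators that starts at a positive operator stays positive. Thus $P_m(c)$ is positive.

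Finally, $P^0_1(c)=R^0_1(c)=1-c^2$. In particular $R^0_1(1)=0=R^1_1(1)$, so $R^0_m(1)=R^1_m(1)$ for all $m\ge1$. Equation \eqref{eq:limit} holds for $m=1$, and it follows for all $m$ from the second line of \eqref{eq:recursion}.
\end{proof}

For $(d,c)\neq(0,1)$ and $m\ge d$ we set
\[
 Y^d_{m+1}(c)=P^d_{m+1}(c)^{1/2}\bigl(1\ot P^d_m(c)^{-1/2}\bigr)\in\B_{m+1}.
\]
We have $Y^0_1(c)=\sqrt{1-c^2}$. In higher degrees the factors $1-c^2$ cancel. By \eqref{eq:limit}, each $Y^d_m$ therefore extends to a norm continuous function on $[0,1]$, and
\begin{equation}\label{eq:endpoints}
 Y^0_1(1)=0,\qquad Y^0_m(1)=Y^1_m(1)\quad(m\ge2).
\end{equation}
This identity joins the two paths.

\subsection{The deformed relations}
Fix $d$ and $c$. Define operators
\[
 \Lambda:H\ot\F^d\to\F^d,\qquad K:H\ot\F^d\to\F^d\ot H
\]
by setting $\Lambda=Y^d_{m+1}(c)$ and $K=cC_m$ on $H\ot H^{\ot m}$.

\begin{lemma}\label{lem:relations}
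We have $\|K\|\leq1$, $\|\Lambda\|^2\le(1-\rho)^{-1}$, and
\begin{align}
 \Lambda^*\Lambda+K^*K&=1+(1\ot\Lambda)T_1(1\ot\Lambda^*),\label{eq:r1}\\
 (\Lambda^*\ot1)K&=(1\ot K)T_1(1\ot\Lambda^*),\label{eq:r2}\\
 (K^*\ot1)(1_{\F^d}\ot T)(K\ot1)&=(1\ot K)T_1(1\ot K^*).\label{eq:r3}
\end{align}
The first two identities hold on $H\ot\F^d$ and the third on $H\ot\F^d\ot H$.
\end{lemma}

\begin{proof}
Multiplying \eqref{eq:symmetric} on both sides by $1\ot P^d_m(c)^{-1/2}$ gives \eqref{eq:r1} on $H\ot H^{\ot m}$. The case $(d,c)=(0,1)$ follows by continuity. The bound on $\Lambda$ follows from \eqref{eq:r1} by induction on the degree, as in Lemma~\ref{lem:wold}.

Both sides of \eqref{eq:r2} vanish on $H\ot H^{\ot d}$. For $m>d$ we have $(1\ot C_{m-1})T_1=C_m$. On $H\ot H^{\ot m}$, identity \eqref{eq:r2} is therefore $c$ times \eqref{eq:slide} with $x=Y^d_m(c)^*$.

On $H\ot H^{\ot m}\ot H$, the two sides of \eqref{eq:r3} are $c^2(C_m^*\ot1)C_{m+1}$ and $c^2C_{m+1}(1\ot C_m^*)$. They agree by \eqref{eq:slide}.
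\end{proof}

\begin{proposition}\label{prop:hom}
Define $\bL:H\ot\F^d\ot\F\to\F^d\ot\F$ by
\[
 \bL=\Lambda\ot1+(1_{\F^d}\ot L)(K\ot1).
\]
Then $\ell(\xi)\mapsto\bL(\xi\ot\cdot\,)$ extends to a unital $*$-homomorphism
\[
 \pi^d_c:\mathcal T(H,T)\to B(\F^d\ot\F).
\]
The maps $\pi^0_0$ and $\pi^1_0$ take values in $B(\F^d)\ot1$. With respect to $\F^0=\C\Omega\oplus\F^1$ we have
\begin{equation}\label{eq:split}
 \pi^0_1=\mathrm{id}\oplus\pi^1_1 .
\end{equation}
\end{proposition}

\begin{proof}
Write $\bL=V+W$ with $V=\Lambda\ot1$ and $W=(1_{\F^d}\ot L)(K\ot1)$. We claim that
\begin{align*}
 V^*V&=1-K^*K\ot1+(1\ot V)T_1(1\ot V^*),\\
 V^*W&=(1\ot W)T_1(1\ot V^*),\\
 W^*W&=K^*K\ot1+(1\ot W)T_1(1\ot W^*).
\end{align*}
The first line is \eqref{eq:r1}. For the other two, put $L'=1_H\ot1_{\F^d}\ot L$. Then
\[
 V^*W=L'\bigl[(\Lambda^*\ot1)K\ot1_\F\bigr],
\]
and \eqref{eq:r2} gives the second line. The Wick relation \eqref{eq:wick} for $L$ gives
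\[
 W^*W=K^*K\ot1+L'\bigl[(K^*\ot1)(1_{\F^d}\ot T)(K\ot1)\ot1_\F\bigr]L'^*,
\]
and \eqref{eq:r3} gives the third line.

Adding the three lines and the adjoint of the second shows that $\bL$ satisfies \eqref{eq:wick}. Since $\bL$ raises the total degree of $\F^d\ot\F$ by one, Lemma~\ref{lem:wold} yields the $*$-homomorphism.

At $c=0$ we have $K=0$, so $\bL=\Lambda\ot1$. Now let $d=0$ and $c=1$. On $H\ot\C\Omega$ we have $\Lambda=0$ and $K=1$, so $\bL$ acts as $L$ on $\C\Omega\ot\F$. On $H\ot\F^1$ the operators $\Lambda$ and $K$ agree with those for $d=1$, by \eqref{eq:endpoints}. This proves \eqref{eq:split}.
\end{proof}

\section{A Fredholm operator on the graded Fock space}\label{sec:fredholm}

Fix a Gaussian triple $(H,T,H_\R)$ with an action $u$ of $G$, and let $A$ be its Gaussian algebra.

\subsection{Doubling the one-particle space}
Grade $\C^2$ by declaring the basis vector $f_0$ even and $f_1$ odd. Let
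\[
 \Sigma(f_a\ot f_b)=(-1)^{ab}f_b\ot f_a
\]
be the graded flip. Put $\widehat H=H\ot\C^2$, and identify $\widehat H^{\ot m}$ with $H^{\ot m}\ot(\C^2)^{\ot m}$. Then $\widehat T=T\ot\Sigma$ is an even twist on $\widehat H$ of norm $\rho$. We identify $H$ with $H\ot f_0$.

We apply Section~\ref{sec:paths} to $(\widehat H,\widehat T)$ and write $\V^d=\bigoplus_{m\ge d}\widehat H^{\ot m}$. This space is graded by the parity of the number of odd factors. The group acts on it by $U_g=\bigoplus_m(u_g\ot1)^{\ot m}$.

Let $e$ be the projection of $\widehat H$ onto $H$. Since $\widehat T(e\ot1)=(1\ot e)\widehat T$, the operator $(e\ot1)\widehat T(e\ot1)$ equals $T$ on $H\ot H$ and vanishes on its complement. Hence the creation operators of $\widehat T$ indexed by $H$ satisfy the Wick relation for $T$. By Lemma~\ref{lem:wold}, we may regard $A$ as a subalgebra of $\mathcal T(\widehat H,\widehat T)$.

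From now on, $\pi^d_c$ denotes the restriction to $A$ of the homomorphism that Proposition~\ref{prop:hom} associates with $(\widehat H,\widehat T)$. It is equivariant, because $U_g$ commutes with every $\widehat T_k$.

Let $Y^d(c)\in B(\V^d)$ equal $Y^d_m(c)$ in degree $m>d$ and zero in degree $d$. These operators are uniformly bounded by Lemma~\ref{lem:relations}, and norm continuous in each degree. So $c\mapsto Y^d(c)$ is $*$-strongly continuous. Put
\begin{equation}\label{eq:lambda}
 \lambda^d_c(\xi)=Y^d(c)\,\ell_0(\xi),\qquad\xi\in H .
\end{equation}

\begin{lemma}\label{lem:coideal}
The range of $\pi^d_c$ is even and lies in $B(\V^d)\ot A$. More precisely, $A$ is generated by elements $s(\xi)$ for which
\begin{equation}\label{eq:coideal}
 \pi^d_c(s(\xi))=\bigl(\lambda^d_c(\xi)+\lambda^d_c(\xi)^*\bigr)\ot1+c\sum_\beta k_\beta\ot s(\eta_\beta).
\end{equation}
Here the sum is finite, $\eta_\beta\in H_\R$, and the $k_\beta$ are bounded self-adjoint operators that do not depend on $c$. They preserve the degree and act only on the factor $H^{\ot m}$ of $\widehat H^{\ot m}$. In case \textup{(a)} they are scalar on each $H_{i_1}\ot\dots\ot H_{i_m}$.
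\end{lemma}

\begin{proof}
Suppose we find self-adjoint $k_\beta$ with $K(\xi\ot v)=c\sum_\beta k_\beta v\ot\eta_\beta$. Then
\[
 \bL(\xi\ot\cdot\,)=\lambda^d_c(\xi)\ot1+c\sum_\beta k_\beta\ot\ell(\eta_\beta),
\]
and adding the adjoint gives \eqref{eq:coideal}. The vector $\xi$ is even, so $\Sigma$ contributes no signs to $K(\xi\ot v)$.

In case (a), take $\xi\in H_\R\cap H_i$. There is a single term, with $\eta=\xi$. Its coefficient $k$ is multiplication by $q_{ii_1}\cdots q_{ii_m}$ on $H_{i_1}\ot\dots\ot H_{i_m}$.

In case (b), take $\xi=\eta_\alpha$. Then $k_\beta=\delta_{\alpha\beta}$ in degree zero, and in degree $m\geq1$ we have
\[
 k_\beta=\sum_{\alpha_1,\dots,\alpha_{m-1}}t_{\alpha\alpha_1}\ot t_{\alpha_1\alpha_2}\ot\dots\ot t_{\alpha_{m-1}\beta}.
\]
This is self-adjoint. To bound it, choose complex linear functionals $\phi_\beta$ on $H$ with $\operatorname{Re}\phi_\beta(\eta_{\beta'})=\delta_{\beta\beta'}$. Then $k_\beta$ is the real part of the operator $v\mapsto(1\ot\phi_\beta)C_m(\eta_\alpha\ot v)$. Its norm is thus at most $\|\phi_\beta\|\|\eta_\alpha\|$ in every degree.
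\end{proof}

\subsection{An almost invariant one-particle operator}
If $H$ is finite dimensional, we put $h=0$ and $b_g=0$. Otherwise we are in case (a), and we use the following standard construction.

\begin{lemma}\label{lem:h}
Let $(e_n)$ be an orthonormal basis of $H$ contained in $\bigcup_iH_i$. There is a positive self-adjoint operator $h$ with compact resolvent, diagonal in this basis, such that
\[
 u_ghu_g^*=h+b_g,\qquad g\in G,
\]
where $b_g$ is bounded and depends norm continuously on $g$.
\end{lemma}

\begin{proof}
Let $p_k$ be the projection onto the span of $e_1,\dots,e_k$. Choose increasing compact sets $X_n\subset G$ whose interiors cover $G$. The functions $g\mapsto u_gp_ku_g^*-p_k$ are uniformly bounded in $C(X_n,K(H))$ and tend to zero weakly at each point. By dominated convergence they tend to zero weakly in $C(X_n,K(H))$. Mazur's theorem gives a finite convex combination $a_n$ of the $p_k$, $k\ge n$, with
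\[
 \|u_ga_nu_g^*-a_n\|\le2^{-n},\qquad g\in X_n .
\]
Put $h=\sum_n(1-a_n)$. Its diagonal entries are finite, because $a_ne_k=e_k$ for $n\ge k$. They tend to infinity, because each $a_n$ has finite rank. The series $b_g=\sum_n(a_n-u_ga_nu_g^*)$ converges in norm, locally uniformly in $g$. The partial sums of $h$ converge in the strong resolvent sense, which gives the stated identity.
\end{proof}

\subsection{The Dirac operator and its phase}
Let $\varepsilon$ be the grading operator of $\C^2$, and let $\sigma$ exchange $f_0$ and $f_1$. On $(\C^2)^{\ot m}$ put
\[
 \sigma_k=\varepsilon^{\ot(k-1)}\ot\sigma\ot1^{\ot(m-k)},\qquad1\le k\le m .
\]
These are anticommuting odd self-adjoint unitaries. We have $\Sigma(\sigma\ot1)=(\varepsilon\ot\sigma)\Sigma$, and $\Sigma$ commutes with $\varepsilon\ot\varepsilon$. Hence conjugation by $\Sigma_k$ exchanges $\sigma_k$ with $\sigma_{k+1}$ and fixes the other $\sigma_j$.

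Let $h_k$ denote $h$ acting on the $k$-th factor of $H^{\ot m}$. For $m\ge1$ define
\[
 D_m=\sum_{k=1}^m(m+h_k)\ot\sigma_k\qquad\text{on }\widehat H^{\ot m}.
\]
This is a direct sum of self-adjoint $2^m\times2^m$ matrices, one for each tensor product of basis vectors of $H$. Its square is $\sum_k(m+h_k)^2\ot1$. Thus $D_m$ has compact resolvent and
\begin{equation}\label{eq:gap}
 |D_m|\ge m^{3/2}.
\end{equation}
Let $F$ be the operator on $\V^0$ that is zero on $\C\Omega$ and equals $\sgn(D_m)$ on $\widehat H^{\ot m}$. It is odd and self-adjoint, and $1-F^2$ has rank one.

\begin{proposition}\label{prop:F}
The operator $F$ has the following properties.
\begin{enumerate}[\upshape(1)]
\item It commutes with every $Y^d(c)$ and with the operators $k_\beta$ of Lemma~\ref{lem:coideal}.
\item For every $\xi\in H$, the commutator $[F,\ell_0(\xi)]$ is compact.
\item The operator $U_gFU_g^*-F$ is compact and depends norm continuously on $g$.
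\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $Th_1=h_2T$ and $Th_2=h_1T$ on the span of the basis tensors. Indeed, either $h=0$, or $T$ sends $e_n\ot e_{n'}$ to a multiple of $e_{n'}\ot e_n$. Therefore $\widehat T_k$ intertwines the $k$-th and $(k+1)$-st terms of $D_m$, in both directions, and commutes with the other terms. So $\sgn(D_m)$ commutes with every $\widehat T_k$, and hence with $Y^d_m(c)$. By Lemma~\ref{lem:coideal}, each $k_\beta$ commutes with all $h_j$ and all $\sigma_j$.

For (2) and (3) we use a standard estimate; compare \cite{BJ}. Let $D,D'$ be self-adjoint operators with compact resolvents and $|D|,|D'|\ge\delta>0$. Let $x$ be a bounded operator that maps a core of $D$ into the domain of $D'$, and suppose that $b=D'x-xD$ is bounded. Then
\[
 \sgn(D')x-x\sgn(D)=-\frac1\pi\int_\R(D'-it)^{-1}\,b\,(D-it)^{-1}\,dt .
\]
The integrand is compact and has norm at most $\|b\|/(\delta^2+t^2)$. So the left side is compact, and
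\begin{equation}\label{eq:sign}
 \|\sgn(D')x-x\sgn(D)\|\le\|b\|/\delta .
\end{equation}

(2) By linearity and density, we may take $\xi$ to be a unit eigenvector of $h$. Since $\xi$ is even,
\[
 D_{m+1}(\xi\ot v)-\xi\ot D_mv=\bigl((m+1+h)\xi\ot f_1\bigr)\ot v+\xi\ot\sum_{k=1}^m\sigma_kv .
\]
The right side has norm at most $(2m+1+\|h\xi\|)\|v\|$. By \eqref{eq:gap} and \eqref{eq:sign}, the block of $[F,\ell_0(\xi)]$ from degree $m$ to degree $m+1$ is compact and has norm $O(m^{-1/2})$. The direct sum of these blocks is compact.

(3) We have $U_gD_mU_g^*=D_m+\sum_k(b_g)_k\ot\sigma_k$, and the last sum has norm at most $m\|b_g\|$. The block of $U_gFU_g^*-F$ in degree $m\geq1$ is therefore compact, of norm at most $m^{-1/2}\|b_g\|$. Hence $U_gFU_g^*-F$ is compact, of norm at most $\|b_g\|$. This gives continuity at the identity of $G$, and so everywhere.
\end{proof}

\section{The $KK$-equivalence}\label{sec:main}

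We now combine the two constructions. Theorem~\ref{thm:intro} is a special case of the following result.

\begin{theorem}[$KK$-equivalence with the scalars]\label{thm:main}
Let $A$ be the Gaussian algebra of a Gaussian triple with an action of $G$. Then the unital inclusion $\iota:\C\to A$ is a $KK^G$-equivalence.
\end{theorem}

\begin{proof}
Fix $d\in\{0,1\}$ and a generator $s(\xi)$ as in Lemma~\ref{lem:coideal}. The family $Y^d(c)$ is bounded and $*$-strongly continuous. By \eqref{eq:lambda} and \eqref{eq:coideal}, the function $c\mapsto\pi^d_c(s(\xi))$ therefore defines an adjointable operator on the Hilbert module $\V^d\ot C([0,1],A)$. Each $\pi^d_c$ is contractive, so these operators extend to an equivariant representation of $A$ on that module.

By Proposition~\ref{prop:F}(1),
\[
 [F\ot1,\pi^d_c(s(\xi))]=(z_c-z_c^*)\ot1,\qquad z_c=Y^d(c)\,[F,\ell_0(\xi)].
\]
By Proposition~\ref{prop:F}(2), the factor $[F,\ell_0(\xi)]$ is compact. Hence $z_c$ is compact and norm continuous in $c$. Together with Proposition~\ref{prop:F}(3), this shows that $(\V^d,\pi^d_c,F)$, $0\le c\le1$, is a homotopy of equivariant Kasparov cycles.

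At $c=0$ we have $\pi^d_0=\varrho^d\ot1$ for a covariant representation $\varrho^d$ of $A$ on $\V^d$. Put
\[
 \gamma_d=[\V^d,\varrho^d,F]\in KK^G(A,\C).
\]
The homotopy gives
\[
 [\V^d,\pi^d_1,F]=[\V^d,\pi^d_0,F]=\iota_*\gamma_d\qquad\text{in }KK^G(A,A).
\]
The decomposition $\V^0=\C\Omega\oplus\V^1$ is preserved by $F$ and by $G$. The vector $\Omega$ is even and invariant, and $F\Omega=0$. By \eqref{eq:split},
\[
 [\V^0,\pi^0_1,F]=[\mathrm{id}_A]+[\V^1,\pi^1_1,F].
\]
Thus $\gamma=\gamma_0-\gamma_1$ satisfies
\[
 \gamma\ot_\C[\iota]=\iota_*\gamma=[\mathrm{id}_A].
\]

For the other product we restrict the representations to the scalars:
\[
 [\iota]\ot_A\gamma=[\V^0,1,F]-[\V^1,1,F]=[\C\Omega,1,0]=[\mathrm{id}_\C].
\]
So $\gamma$ is inverse to $[\iota]$.
\end{proof}

\section{Applications}\label{sec:apps}

Throughout this section $-1<q<1$, and $\Tr$ is the unnormalized matrix trace.

\begin{theorem}[Projections and spectral gaps]\label{thm:gaps}
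Let $A$ be a Gaussian algebra whose vacuum state $\tau$ is a faithful trace, for instance $A=A_q(H_\R)$. Then $(\Tr\ot\tau)(p)$ is an integer for every projection $p\in M_D\ot A$. The spectrum of a self-adjoint $x\in M_D\ot A$ has at most $D$ connected components, and each has mass in $D^{-1}\Z$ for the spectral distribution of $x$.

In particular, $A$ has no projections other than $0$ and $1$, and the spectrum of every self-adjoint element of $A$ is an interval.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main}, $[p]=m[1]$ for some $m\in\Z$, so $(\Tr\ot\tau)(p)=m$. If $p\ne0$, then $m\ge1$ by faithfulness. A partition of the spectrum of $x$ into $k$ nonempty closed sets gives $k$ nonzero projections in $M_D\ot A$ whose traces add up to $D$. Hence $k\le D$. The components are therefore relatively open, and the first assertion applies to their spectral projections. The last sentence is the case $D=1$.
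\end{proof}

Next let $s=(s_1,\dots,s_r)$ be a $q$-Gaussian family, and let $X^{(k)}$ be random $r$-tuples of self-adjoint $n_k\times n_k$ matrices. Fix integers $D_k\geq1$. We call a sequence of polynomials $Q_k\in M_{D_k}\ot\C\langle x_1,\dots,x_r\rangle$ \emph{bounded} if their degrees and the norms of their coefficients are bounded. Consider the hypothesis
\begin{equation}\label{eq:strong}
 \|Q_k(X^{(k)})\|-\|Q_k(s)\|\to0\ \text{ in probability, for all bounded }(Q_k).
\end{equation}
For constant $D_k$ it holds for every strongly convergent model, such as those of \cite{Davis}. For $|q|<\sqrt2-1$ it holds with $D_k>n_k$ for the models of \cite{CC}, after a diagonal choice in the degree.

\begin{theorem}[Exact eigenvalue counts]\label{thm:count}
Assume \eqref{eq:strong}. Let $(Q_k)$ be a bounded sequence of self-adjoint polynomials such that the spectra of the $Q_k(s)$ avoid a fixed neighbourhood of $0$. Then
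\[
 m_k=(\Tr\ot\tau)\bigl(1_{(-\infty,0)}(Q_k(s))\bigr)
\]
is an integer. With probability tending to one, $Q_k(X^{(k)})$ has exactly $m_kn_k$ negative eigenvalues.
\end{theorem}

\begin{proof}
Write $A=A_q(\R^r)$. Let $\mathcal M\subset\prod_kM_{D_k}$ be the unital $C^*$-algebra generated by the finitely many sequences of coefficients of $(Q_k)$. It is separable, and $\mathcal M\ot A$ embeds isometrically in $\prod_k(M_{D_k}\ot A)$. The element $(Q_k(s))_k\in\mathcal M\ot A$ is invertible. Let $p\in\mathcal M\ot A$ be its negative spectral projection.

By Theorem~\ref{thm:main}, the inclusion $\mathcal M\to\mathcal M\ot A$ is a $KK$-equivalence. Hence there are projections $e=(e_k)$ and $f=(f_k)$ in matrix algebras over $\mathcal M$ and a Murray--von Neumann equivalence
\begin{equation}\label{eq:mvn}
 p\oplus(f\ot1)\sim e\ot1 .
\end{equation}
Taking the trace in the $k$-th coordinate gives $m_k=\rank e_k-\rank f_k$.

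The coefficient sequences and the variables generate a countable $*$-algebra over $\mathbb Q(i)$. Every subsequence of the indices has a further subsequence along which \eqref{eq:strong} holds almost surely on this $*$-algebra. Along it, substituting $X^{(k)}$ for $s$ almost surely defines a unital $*$-homomorphism
\[
 \mathcal M\ot A\to\prod_kM_{D_kn_k}\Big/\bigoplus_kM_{D_kn_k}.
\]
It sends $p$ to the class of the negative spectral projections of the $Q_k(X^{(k)})$. Two sequences of projections with equivalent classes in this quotient have equal ranks for all large $k$. By \eqref{eq:mvn}, the number of negative eigenvalues is eventually $n_k(\rank e_k-\rank f_k)=m_kn_k$. The initial subsequence was arbitrary, so the theorem follows.
\end{proof}

\begin{corollary}[Elliott invariant and Cuntz semigroup]
Let $2\le r<\infty$ and $A=A_q(\R^r)$. Every finitely generated projective $A$-module is free, and the unitary group of $A$ is connected. The Elliott invariant of $A$ is that of the Jiang--Su algebra $\mathcal Z$, and
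\[
 \mathrm{Cu}(A)\cong\{0,1,2,\dots\}\sqcup(0,\infty]\cong\mathrm{Cu}(\mathcal Z).
\]
\end{corollary}

\begin{proof}
The algebra $A$ is simple with a unique trace \cite{AJW}, and it has stable rank one and strict comparison \cite[Section~6]{KP}. Stable rank one gives cancellation of projections and identifies the group of components of the unitary group with $K_1(A)$ \cite{Bla,Rieffel}. Theorem~\ref{thm:main} now shows that the unitary group is connected, and that a projection of trace $m$ is equivalent to $1_m$. This also determines the ordered $K_0$-group and its pairing with the trace.

Since $A$ is exact \cite{KN}, its quasitraces are traces \cite{Haagerup}. By \cite{Thiel}, a separable, simple, unital, infinite-dimensional $C^*$-algebra with stable rank one, strict comparison and a unique normalized quasitrace has Cuntz semigroup $V\sqcup(0,\infty]$. Here $V$ is its Murray--von Neumann semigroup, which we have just computed.
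\end{proof}

\begin{corollary}[Invertible extensions]
The only invertible element of the Brown--Douglas--Fillmore semigroup $\mathrm{Ext}(A_q(H_\R))$ is zero.
\end{corollary}

\begin{proof}
For a separable $C^*$-algebra $A$, the invertible elements of $\mathrm{Ext}(A)$ form the group $KK^1(A,\C)$ \cite{Bla}. By Theorem~\ref{thm:main}, this group is $KK^1(\C,\C)=0$.
\end{proof}

For $2\le r<\infty$ and $|q|<\sqrt2-1$, the semigroup $\mathrm{Ext}(A_q(\R^r))$ is nonzero by \cite{CC}. The corollary shows that none of its nonzero classes has an inverse.

\begin{corollary}[Crossed products]
Let $G$ act on $A=A_q(H_\R)$ by a Bogoliubov action. For every separable $G$-$C^*$-algebra $B$, the inclusion
\[
 B\rtimes_rG\to(B\ot A)\rtimes_rG
\]
is a $KK$-equivalence. If $G$ is discrete and its canonical trace takes integer values on $K_0(C^*_r(G))$, then $A\rtimes_rG$ has no nontrivial projections.
\end{corollary}

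\begin{proof}
Tensor the equivalence of Theorem~\ref{thm:main} with $B$ and apply Kasparov's descent \cite{Kas}. For discrete $G$, the canonical trace of $A\rtimes_rG$ is faithful and extends that of $C^*_r(G)$. By the first assertion with $B=\C$, it takes integer values on projections. Every projection is therefore $0$ or $1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJW} T.~Amrutam, D.~Jekel and M.~Wasilewski, \emph{Simplicity of $q$-Gaussian $C^*$-algebras}, arXiv:2606.10723.

\bibitem{BJ} S.~Baaj and P.~Julg, \emph{Th\'eorie bivariante de Kasparov et op\'erateurs non born\'es dans les $C^*$-modules hilbertiens}, C. R. Acad. Sci. Paris S\'er. I \textbf{296} (1983).

\bibitem{Bla} B.~Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge University Press, 1998.

\bibitem{BCKW} M.~Borst, M.~Caspers, M.~Klisse and M.~Wasilewski, \emph{On the isomorphism class of $q$-Gaussian $C^*$-algebras for infinite variables}, Proc. Amer. Math. Soc. \textbf{151} (2023).

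\bibitem{Boz} M.~Bo\.zejko, \emph{Completely positive maps on Coxeter groups and the ultracontractivity of the $q$-Ornstein--Uhlenbeck semigroup}, Banach Center Publ. \textbf{43} (1998).

\bibitem{BKS} M.~Bo\.zejko, B.~K\"ummerer and R.~Speicher, \emph{$q$-Gaussian processes: non-commutative and classical aspects}, Comm. Math. Phys. \textbf{185} (1997).

\bibitem{BS91} M.~Bo\.zejko and R.~Speicher, \emph{An example of a generalized Brownian motion}, Comm. Math. Phys. \textbf{137} (1991).

\bibitem{BS94} M.~Bo\.zejko and R.~Speicher, \emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces}, Math. Ann. \textbf{300} (1994).

\bibitem{CC} M.~Caspers and E.~Chen, \emph{Strongly convergent matrix models for $q$-Gaussian algebras}, arXiv:2607.15100.

\bibitem{Cuntz} J.~Cuntz, \emph{$K$-theoretic amenability for discrete groups}, J. Reine Angew. Math. \textbf{344} (1983).

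\bibitem{Davis} E.~Davis, \emph{Finite-order independence: stability, lifting, and strong convergence}, arXiv:2611.41877.

\bibitem{Germain} E.~Germain, \emph{$KK$-theory of reduced free-product $C^*$-algebras}, Duke Math. J. \textbf{82} (1996).

\bibitem{GS} A.~Guionnet and D.~Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. \textbf{197} (2014).

\bibitem{Haagerup} U.~Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem{HST} U.~Haagerup, H.~Schultz and S.~Thorbj{\o}rnsen, \emph{A random matrix approach to the lack of projections in $C^*_{\rm red}(\mathbb F_2)$}, Adv. Math. \textbf{204} (2006).

\bibitem{Hiai} F.~Hiai, \emph{$q$-deformed Araki--Woods algebras}, in: Operator algebras and mathematical physics, Theta, Bucharest, 2003.

\bibitem{HK} N.~Higson and G.~Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. \textbf{144} (2001).

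\bibitem{JSW} P.~E.~T.~J{\o}rgensen, L.~M.~Schmitt and R.~F.~Werner, \emph{Positive representations of general commutation relations allowing Wick ordering}, J. Funct. Anal. \textbf{134} (1995).

\bibitem{JV} P.~Julg and A.~Valette, \emph{$K$-theoretic amenability for $SL_2(\mathbb Q_p)$, and the action on the associated tree}, J. Funct. Anal. \textbf{58} (1984).

\bibitem{Kas} G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988).

\bibitem{KN} M.~Kennedy and A.~Nica, \emph{Exactness of the Fock space representation of the $q$-commutation relations}, Comm. Math. Phys. \textbf{308} (2011).

\bibitem{KP} M.~Klisse and M.~Pagliero, \emph{A new characterisation of selflessness}, arXiv:2610.32395.

\bibitem{Kuzmin} A.~Kuzmin, \emph{CCR and CAR algebras are connected via a path of Cuntz--Toeplitz algebras}, Comm. Math. Phys. \textbf{399} (2023).

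\bibitem{LS} H.~W.~Lin and D.~Stanford, \emph{A symmetry algebra in double-scaled SYK}, SciPost Phys. \textbf{15} (2023).

\bibitem{PV} M.~Pimsner and D.~Voiculescu, \emph{$K$-groups of reduced crossed products by free groups}, J. Operator Theory \textbf{8} (1982).

\bibitem{Rieffel} M.~A.~Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory \textbf{17} (1987).

\bibitem{Rosso} M.~Rosso, \emph{Quantum groups and quantum shuffles}, Invent. Math. \textbf{133} (1998).

\bibitem{Thiel} H.~Thiel, \emph{Ranks of operators in simple $C^*$-algebras with stable rank one}, Comm. Math. Phys. \textbf{377} (2020).

\bibitem{Zagier} D.~Zagier, \emph{Realizability of a model in infinite statistics}, Comm. Math. Phys. \textbf{147} (1992).

\end{thebibliography}

\end{document}
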